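# The operator space UMD property depends on the exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Haagerup tensor product $C_{p_1}\otimes_h\cdots\otimes_hC_{p_n}$ is a UMD Banach space if and only if $\sum_c|1/p_c-1/p_{c+1}|<1$. It follows that Pisier's property $\mathrm{OUMD}_p$ depends on $p$, and that the column Hilbert space has it for no $p$. We determine the exact range of $p$ for all infinite-dimensional tracial $L_q$-spaces. The same construction shows that the Schatten classes $S_q$, $2<q<\infty$, fail Rubio de Francia's Littlewood–Paley inequality for arbitrary intervals.

## 1. Introduction

Huang and Sukochev [HS] recently proved that the UMD property passes from a symmetric function space to the associated noncommutative space. We consider the other basic construction of noncommutative integration, Pisier's vector-valued spaces $L_p(\mathcal N;E)$ and $S_p[E]$, where $E$ is an operator space [P2].

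For $1<p<\infty$, $E$ is called $\mathrm{OUMD}_p$ if the $\pm1$ transforms of noncommutative martingales are uniformly bounded on $L_p(\mathcal N;E)$ for all hyperfinite tracial $\mathcal N$ [P2, Chapter 4]. Write $C,R$ for the column and row Hilbert spaces, and $C_p=[C,R]_{1/p}$. We settle four problems.

1. Is $\mathrm{OUMD}_p$ independent of $p$, as the classical UMD property is? See [Mu, Q].
2. (Ruan; see [Q, Question 1.1].) Is $C$ an $\mathrm{OUMD}_p$ space for some or all $p$?
3. (Qiu [Q].) Is $C_{p_1}\otimes_h\cdots\otimes_hC_{p_n}$ UMD whenever all $p_c\in(1,\infty)$?
4. Does $S_q$, $2<q<\infty$, have the Littlewood–Paley–Rubio de Francia property [DLV, §1.1]? Does every UMD space of type 2 have it [PSX]?

Here a Banach space $X$ has the property $\mathrm{LPR}_p$, $2\le p<\infty$, if
$$\Big(\mathbb E\Big\|\sum_I\varepsilon_IS_IF\Big\|_{L_p(\mathbb R;X)}^p\Big)^{1/p}\le \mathrm{const}\,\|F\|_{L_p(\mathbb R;X)}$$
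for all finite families of disjoint intervals $I$. The $S_I$ are the Fourier projections and the $\varepsilon_I$ are random signs.

**Previous results.** Pisier and Xu [PX] proved that noncommutative $L_p$-spaces are $\mathrm{OUMD}_p$. Musat [Mu] stated that $S_q$ is $\mathrm{OUMD}_p$ for all $1<p,q<\infty$, but Parcet found a gap in the proof (see [Q]). Two of her results are unaffected [Q, Appendix]:

- $C_q$ is $\mathrm{OUMD}_p$ for all $1<p,q<\infty$.
- $S_q$ is $\mathrm{OUMD}_p$ when $|1/p-1/q|<\min(1/q,1/q')$.

Qiu [Q] showed that the full statement would answer Ruan's question positively. He also showed that the UMD constants of alternating products of $C_p$ and $C_q$, $p\neq q$, tend to infinity with the number of factors.

The property $\mathrm{LPR}_p$ implies UMD and type 2, and these conditions suffice for intervals of equal length [HTY]. For $p>2$ it holds in lattices whose 2-concavification is a UMD Banach lattice [PSX]. Chen and Hong [CH] recently found a Schatten-valued counterexample to an analogue for Vilenkin systems.

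**New results.** Put $H_a=[C,R]_a$ for $0\le a\le1$. For $n\ge2$ and $\theta\in[0,1]^n$, put
$$X_\theta=H_{\theta_1}\otimes_h\cdots\otimes_hH_{\theta_n},\qquad \operatorname{var}(\theta)=\sum_{c=1}^{n-1}|\theta_{c+1}-\theta_c|.$$

**Theorem 1.** *The Banach space $X_\theta$ is UMD if and only if $\operatorname{var}(\theta)<1$.*

**Theorem 2.** *Let all exponents lie in $(1,\infty)$.*

*(a) Let $\mathcal M$ be an infinite-dimensional von Neumann algebra with a normal semifinite faithful trace. Then $L_q(\mathcal M)$ is $\mathrm{OUMD}_p$ if and only if*
$$|1/p-1/q|<\min(1/q,1/q').$$

*(b) Neither $C$ nor $R$ is $\mathrm{OUMD}_p$ for any $p$.*

*(c) With $q_0=p$ and $q_{k+1}=2$, the space $S_{q_1}[S_{q_2}[\cdots[S_{q_k}]\cdots]]$ is $\mathrm{OUMD}_p$ if and only if $\sum_{i=0}^k|1/q_i-1/q_{i+1}|<1/2$.*

*(d) Every nonempty open subinterval of $(1,\infty)$ equals $\{p:E\text{ is }\mathrm{OUMD}_p\}$ for some $E=S_q[S_r]$.*

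For example, $S_4$ and even $\ell_4$ are $\mathrm{OUMD}_p$ exactly when $p>2$. Thus the statement in [Mu] is false, and the range that survived the gap is sharp.

**Theorem 3.** *For $2<q<\infty$, the space $S_q$ fails $\mathrm{LPR}_p$ for every $2\le p<\infty$. In particular, UMD and type 2 do not imply $\mathrm{LPR}_p$.*

The positive assertions follow from the interpolation methods of Musat and Qiu. The new content is the negative assertions, which all come from one construction.

The idea is as follows. If $s_1,\dots,s_m$ are free involutions, then $\prod_a(1+is_a)/\sqrt2$ is unitary. Multiplying each word of length $j$ in its expansion by $\zeta^j$, $|\zeta|=1$, moves a fixed share of its $L_2$-mass to singular values of order $(1+m(\operatorname{Im}\zeta)^2)^{1/2}$. Using Ramsey's theorem, we build finite matrix models in which truncation by word length is essentially a triangular truncation. Triangular truncations are bounded in the presence of UMD, and comparing these two facts gives the sharp condition.

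## 2. Preliminaries and the positive half of Theorem 1

Write $H_a(I)$ for the version of $H_a$ on $\ell_2(I)$. Tensors are regarded as functions on products of finite index sets, which we identify with subsets of $\mathbb N$. The norm of $X_\theta$ is $\|\cdot\|_\theta$, and the Euclidean norm is $\|\cdot\|_2$. Define $t=t(\theta)$ by
$$1/t=(1+\theta_1-\theta_n)/2,$$
so that $t(1-\theta)=t'$. We use these standard facts [P1, P2, P3].

**(F1)** The Haagerup product is associative and injective, and it commutes with complex interpolation (Kouba's theorem). For rectangular matrices $W_c$ over operator spaces, $\|W_1\odot\cdots\odot W_n\|_h\le\prod\|W_c\|$.

**(F2)** Unitaries act completely isometrically on $H_a$, and $H_a(I)\otimes_hH_a(J)=H_a(I\times J)$ completely isometrically. As a Banach space, $H_a\otimes_hH_b$ is the Schatten class of exponent $2/(1+a-b)$.

**(F3)** On finite index sets, $X_\theta^*=X_{1-\theta}$ under the bilinear pairing $\langle g,f\rangle=\sum_i g(i)f(i)$.

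**(F4)** For rectangular scalar matrices $W_w$, the norm of $\sum_wW_w\otimes e_w$ as a matrix over $H_a$ is at most
$$\Big\|\sum W_w^*W_w\Big\|^{(1-a)/2}\Big\|\sum W_wW_w^*\Big\|^{a/2}.$$

**(F5)** $S_p[E]=H_{1/p}\otimes_hE\otimes_hH_{1-1/p}$ completely isometrically.

We also use that $S_q$ is UMD exactly when $1<q<\infty$, and that UMD passes to subspaces, duals and complex interpolation spaces. The Riesz projection is bounded on $L_2(\mathbb T;Y)$ when $Y$ is UMD. See [HNVW].

**Proof of sufficiency in Theorem 1.** Let $v=\operatorname{var}(\theta)<1$. If $v=0$, then $X_\theta$ is a Hilbert space, so assume $v>0$.

As in [Q], the Banach space $X_\theta$ is unchanged when a constant vector is added to $\theta$, provided the result lies in the cube. Indeed, put $r=\max\theta-\min\theta\in(0,1)$ and $\theta^\circ=(\theta-\min\theta)/r$. The admissible translates of $\theta$ are $r\theta^\circ+(1-r)\gamma\mathbf 1$ with $0\le\gamma\le1$. The corresponding spaces are $[X_{\theta^\circ},X_{\gamma\mathbf 1}]_{1-r}$, and $X_{\gamma\mathbf 1}$ has the Euclidean norm for every $\gamma$.

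For each $c$ with $\theta_{c+1}\ne\theta_c$, choose $\theta^{(c)}\in[0,1]^n$ with a single jump, between $c$ and $c+1$, of size $v\operatorname{sgn}(\theta_{c+1}-\theta_c)$. By (F2), $X_{\theta^{(c)}}$ is a reflexive Schatten class. The convex combination $\sum_c v^{-1}|\theta_{c+1}-\theta_c|\,\theta^{(c)}$ is a translate of $\theta$. Interpolation finishes the proof. ∎

A *triangular truncation* is a map
$$(Tg)(i_1,\dots,i_n)=\mathbf 1[\alpha(i_1)\le\beta(i_n)]\,g(i_1,\dots,i_n),$$
where $\alpha$ and $\beta$ are integer-valued functions.

**Lemma 4.** *Let $Y\subset X_\theta$ be the closed span of a set of coordinate tensors. If $Y$ is UMD, then triangular truncations are uniformly bounded on the finitely supported elements of $Y$.*

*Proof.* By (F1) and (F2), multiplication by $z^{\beta(i_n)-\alpha(i_1)}$ is an isometry $U_z$ of $Y$ for $z\in\mathbb T$. The Riesz projection sends $z\mapsto U_zg$ to $z\mapsto U_zTg$. ∎

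## 3. Two norm estimates

Let $V$ be a set of cardinality $d$. For $V\times V$ matrices $y_1,\dots,y_{n-1}$, define a tensor on $V^n$ by
$$[y_1,\dots,y_{n-1}](w_1,\dots,w_n)=\prod_{c=1}^{n-1}y_c(w_c,w_{c+1}).$$

For $A\ge1$, call a matrix $y$ *$A$-balanced* if it has a factorization $y=BD$ with
$$\|B\|^2,\ \|D\|^2\le3A^{1/2},\qquad (BB^*)_{ww},\ (D^*D)_{ww}\le3A^{-1/2}\quad(w\in V).$$
Unitary matrices are 1-balanced. Entrywise conjugation preserves the property.

**Lemma 5.** *If $y_c$ is $A_c$-balanced for each $c$, then*
$$\|[y_1,\dots,y_{n-1}]\|_\theta\le3^nd^{1/t}\prod_{c=1}^{n-1}A_c^{(\theta_{c+1}-\theta_c)/2}.$$

*Proof.* Write $y_c=B_cD_c$. Let $D_0$ be the row of ones and $B_n$ the column of ones, and put $A_0=A_n=1$. For $1\le c\le n$ set $W^c_w=D_{c-1}e_we_w^*B_c$. The value of our tensor at $(w_1,\dots,w_n)$ is $W^1_{w_1}\cdots W^n_{w_n}$. Moreover,
$$\sum_w(W_w^c)^*W_w^c=B_c^*\operatorname{diag}(D_{c-1}^*D_{c-1})B_c,\qquad
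\sum_wW_w^c(W_w^c)^*=D_{c-1}\operatorname{diag}(B_cB_c^*)D_{c-1}^*.$$
The first sum has norm at most $9(A_c/A_{c-1})^{1/2}$, with an extra factor $d$ when $c=n$. The second has norm at most $9(A_{c-1}/A_c)^{1/2}$, with an extra factor $d$ when $c=1$. By (F1) and (F4), the tensor has norm at most
$$3^nd^{\theta_1/2+(1-\theta_n)/2}\prod_{c=1}^n(A_c/A_{c-1})^{(1-2\theta_c)/4}.$$
This is the stated bound. ∎

In the next lemma, the two new outer factors are merged with the first and last factors by (F2).

**Lemma 6.** *Suppose $t<\infty$. If $(\eta_k)$ and $(\eta'_k)$ are finite orthonormal systems and $Y_k\in X_\theta$, then*
$$\Big\|\sum_k\eta_k\otimes Y_k\otimes\eta_k'\Big\|_\theta\le\Big(\sum_k\|Y_k\|_\theta^t\Big)^{1/t}.$$

*Proof.* We may assume all $Y_k\ne0$. Put $a_k=\|Y_k\|_\theta^{t\theta_1/2}$ and $b_k=\|Y_k\|_\theta^{t(1-\theta_n)/2}$. The tensor equals
$$\operatorname{row}(a_k\eta_k)\odot\operatorname{diag}(Y_k/\|Y_k\|_\theta)\odot\operatorname{col}(b_k\eta_k').$$
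The row has norm $\|a\|_{\ell_\infty}$ over $C$ and $\|a\|_{\ell_2}$ over $R$. By interpolation, its norm over $H_{\theta_1}$ is at most $\|a\|_{\ell_{2/\theta_1}}$. Likewise, the column has norm at most $\|b\|_{\ell_{2/(1-\theta_n)}}$. The diagonal matrix has norm one. Apply (F1). ∎

## 4. Making word length triangular

Suppose $V=V_0\sqcup V_1$ is finite and $s_1,\dots,s_M$ are involutions of $V$, each exchanging $V_0$ and $V_1$. A *path* is a sequence $(v_0,\dots,v_M)$ with $v_a\in\{v_{a-1},s_av_{a-1}\}$. There are $2^M|V|$ paths.

Let $j$ be the number of steps with $v_a\ne v_{a-1}$, and let $\omega$ be the number of steps from $V_1$ to $V_0$. Since the moves alternate in direction,
$$|2\omega-j|\le1.\tag{1}$$

**Lemma 7.** *Let $K\ge M\ge1$ and $r_0\ge1$ be integers, and let $\varepsilon>0$. There are $V$ and $s_1,\dots,s_M$ as above, and functions $\alpha,\beta:\{0,\dots,K\}\times V\to\mathbb Z$, strictly increasing in the first variable, with the following properties.*

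*(i) No nonempty reduced word of length at most $r_0$ in the $s_a$ has a fixed point.*

*(ii) All but a proportion at most $\varepsilon$ of the paths satisfy*
$$\alpha(l,v_0)\le\beta(l',v_M)\iff l+\omega\le l'\qquad(0\le l\le K-M,\ 0\le l'\le K).$$

*Proof.* **Step 1: four interval systems.** Given integers $\xi=(\xi_{-2}<\xi_{-1}<\dots<\xi_{4K+3})$, define for $0\le l\le K$
$$P^0_l=[\xi_{4l},\xi_{4l+1}],\qquad P^1_l=[\xi_{4l+2},\xi_{4l+3}],$$
$$Q^0_l=[\xi_{4l-2},\xi_{4l+1}],\qquad Q^1_l=[\xi_{4l},\xi_{4l+3}].$$
Each of $P^0,P^1,Q^0,Q^1$ is an increasing sequence of $K+1$ disjoint intervals. We identify it with its set of $2K+2$ endpoints. We have
$$P_l^0\subset Q_l^0,\qquad P_l^0\subset Q_l^1,\qquad P_l^1\subset Q_l^1,\qquad P_l^1\subset Q_{l+1}^0,\tag{2}$$
the last for $l<K$. Thus the index increases exactly when the superscript passes from 1 to 0.

**Step 2: matching the distributions.** This step is a standard combination of Ramsey's theorem and duality; compare [Pe, Mo]. Put $\eta=\varepsilon/(3M)$. Let $\phi_0,\phi_1$ be $[0,1]$-valued functions on the $(2K+2)$-subsets of $\{1,\dots,n_0\}$. Colour such a subset $S$ by
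$$(\lfloor \phi_0(S)/\eta\rfloor,\lfloor \phi_1(S)/\eta\rfloor).$$
If $n_0$ is large enough in terms of $K$ and $\eta$, Ramsey's theorem gives a tuple $\xi$ in $\{1,\dots,n_0\}$ all of whose $(2K+2)$-subsets have the same colour. For this tuple,
$$\sum_{e=0}^1\big(\phi_e(Q^e(\xi))-\phi_e(P^e(\xi))\big)\le2\eta.$$

By the minimax theorem, there is one probability distribution on tuples for which this inequality holds in expectation for all $\phi_0,\phi_1$. For each $e$, the laws of $Q^e$ and $P^e$ are then within $2\eta$ in total variation.

Approximate this distribution by a rational one. We obtain a finite list $(\xi^\lambda)_{\lambda\in\Lambda}$, with repetitions, for which these distances are at most $3\eta$. Write $P^e(\lambda)=P^e(\xi^\lambda)$, and similarly for $Q^e$. Matching equal values gives permutations $\pi_0,\pi_1$ of $\Lambda$ such that, for each $e$,
$$Q^e(\lambda)=P^e(\pi_e\lambda)\tag{3}$$
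for all but a proportion at most $\varepsilon/M$ of the $\lambda$.

**Step 3: the involutions.** Put $V_e=\{e\}\times\Lambda$. For $v=(e,\lambda)$ define
$$\gamma_a(v)=\pi_e^a\lambda,\qquad s_av=(1-e,\ \pi_{1-e}^{-a}\pi_e^a\lambda).$$
Then $s_a$ is an involution, $\gamma_a(s_av)=\gamma_a(v)$, and $\gamma_{a+1}(v)=\pi_e\gamma_a(v)$. Set
$$\alpha(l,v)=\min P_l^e(\gamma_1(v)),\qquad\beta(l,v)=\max Q_l^e(\gamma_M(v)).$$

Consider a uniformly random path, with $v_a\in V_{e_a}$. Each $v_a$ is uniform on $V$. By (3), with probability at least $1-\varepsilon$,
$$Q^{e_a}(\gamma_a(v_a))=P^{e_a}(\gamma_{a+1}(v_a))\qquad(1\le a<M).$$
For such a path, apply (2) and these equalities alternately, using $\gamma_a(v_{a-1})=\gamma_a(v_a)$. This gives
$$P_l^{e_0}(\gamma_1(v_0))\subset Q_{l+\omega}^{e_M}(\gamma_M(v_M))\qquad(0\le l\le K-M).$$
The intervals $Q_{l'}^{e_M}(\gamma_M(v_M))$ are disjoint and increasing in $l'$, so (ii) follows.

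**Step 4: removing short cycles.** The free product $\mathbb Z_2^{*M}$ is residually finite. Choose a finite quotient $\Gamma$ in which all nonempty reduced words of length at most $r_0$ are nontrivial. Replace $V$ by $V\times\Gamma$ with the diagonal action, and let $\alpha,\beta$ ignore the new coordinate. This gives (i) and preserves (ii). ∎

## 5. Products of free involutions

Let $\tau$ be the canonical trace of the reduced group $C^*$-algebra of $\mathbb Z_2^{*m}$, with generators $s_1,\dots,s_m$. For $\zeta\in\mathbb T$ put
$$x(\zeta)=2^{-m/2}(1+i\zeta s_1)\cdots(1+i\zeta s_m),\qquad A=1+m(\operatorname{Im}\zeta)^2.\tag{4}$$
Note that $x(1)$ is unitary. Fix a continuous $\varphi:[0,\infty)\to[0,1]$ that equals 1 on $[1/4,2]$ and is supported in $[1/8,4]$.

The next lemma rests on the linear growth of variance under free multiplication, which is familiar in free probability.

**Lemma 8.** *For $x=x(\zeta)$, we have $\tau(x^*x)=1$ and*
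$$\rho:=\tau\big(x^*x\,\varphi(x^*x/A)\big)\in[1/9,1].$$

*Proof.* Put $\kappa=\operatorname{Im}\zeta$. The factor $b=(1+i\zeta s_m)/\sqrt2$ satisfies $bb^*=1-\kappa s_m$. Let $\mu_k(m)=\tau((x^*x)^k)$, and let $h$ be the element $x^*x$ formed from the first $m-1$ generators. Then
$$\mu_k(m)=\tau\big((h(1-\kappa s_m))^k\big).$$
Terms with an odd number of occurrences of $s_m$ have trace zero. Also $\tau(h's_mh''s_m)=\tau(h')\tau(h'')$ for $h',h''$ in the algebra of the first $m-1$ generators, as one checks on group elements. Hence
$$\mu_1(m)=1,\qquad\mu_2(m)=\mu_2(m-1)+\kappa^2,\qquad\mu_3(m)=\mu_3(m-1)+3\kappa^2\mu_2(m-1).$$
It follows that $\mu_2(m)=A$ and
$$\mu_3(m)=1+3m\kappa^2+\tfrac32m(m-1)\kappa^4\le\tfrac32A^2.$$

Let $\mu$ be the spectral distribution of $x^*x$. Then $s\,d\mu(s)$ is a probability measure with mean $A$ and variance at most $A^2/2$. By Chebyshev's inequality, it gives mass at least $1/9$ to $(A/4,7A/4)$. ∎

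**Lemma 9.** *Given $m$, $\zeta$ and $\eta>0$, there is $r_0\geq 2m$ with the following property. Let $s_1,\dots,s_m$ be involutions of a finite set $V$ satisfying Lemma 7(i), and regard them as permutation matrices. Define $x=x(\zeta)$ by (4), and put $y=x\varphi(x^*x/A)$. Then:*

- *the rows of $x$ have Euclidean norm one, and those of $y$ have norm at most one;*
- *$|(xy^*)_{ww}-\rho|\le\eta$ for every $w\in V$;*
- *$y$ is $A$-balanced.*

*Proof.* Every diagonal entry of a word of length at most $r_0$ equals the trace $\tau$ of that word. Thus $xx^*$ and $x^*x$ have all diagonal entries equal to one. Since $yy^*\le xx^*$, the first assertion follows.

Next, $xy^*=xx^*\varphi(xx^*/A)$. In every unitary representation, the spectrum of $xx^*$ lies in $[0,2^m]$. Approximate $s\varphi(s/A)$ on this interval within $\eta/2$ by a polynomial. Taking $r_0$ at least $2m$ times its degree gives the second assertion.

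Finally, write $x=u|x|$ with $u$ unitary. Put $D=(|x|\varphi(|x|^2/A))^{1/2}$ and $B=uD$. Then $y=BD$ and $\|B\|^2=\|D\|^2\le2A^{1/2}$. The support condition on $\varphi$ gives
$$D^*D\le(8/A)^{1/2}x^*x,\qquad BB^*\le(8/A)^{1/2}xx^*.$$
Taking diagonal entries proves the third assertion. ∎

## 6. The construction, and necessity in Theorem 1

Assume for now that
$$|\theta_1-\theta_n|<1,\qquad\delta:=\sum_{c=1}^{n-1}(\theta_{c+1}-\theta_c)_+>0.$$
Thus $1<t<\infty$. Call $c$ *active* if $\theta_{c+1}>\theta_c$, and let $\nu\ge1$ be the number of active indices. Implicit constants depend only on $\theta$.

### Parameters

Put $L=16\cdot9^\nu$. Let $m$ be a large multiple of 4, put $M=\nu m$, and choose an integer $N$ with
$$L\sqrt M\le N\le2L\sqrt M.$$
For integers $k$ in $\mathcal K=\{k:L\le k\le N/L\}$, put
$$\zeta_k=e^{\pi ik/N},\qquad z_k=\zeta_k^2,\qquad A_k=1+m\sin^2(\pi k/N).$$
Then
$$4k\le N|1-z_k|\le2\pi k,\qquad A_k\ge k^2/(\nu L^2).\tag{5}$$

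Choose $r_0$ so that Lemma 9 holds for all these $\zeta_k$, with $\eta=1/(\nu L)$. Apply Lemma 7 with $K=N+M$ and $\varepsilon=(2NL)^{-2}$. Put $d=|V|$.

### The tensors

Divide $s_1,\dots,s_M$ into $\nu$ consecutive blocks of length $m$, and assign the blocks in order to the active indices. For active $c$, let $x_c(\zeta)$ be the product (4) over its block, and put
$$y_{c,k}=x_c(\zeta_k)\,\varphi\big(x_c(\zeta_k)^*x_c(\zeta_k)/A_k\big).$$
For inactive $c$, let both matrices be the identity. Define
$$G_\zeta=[x_1(\zeta),\dots,x_{n-1}(\zeta)],\qquad G=G_1,\qquad Y_k=[y_{1,k},\dots,y_{n-1,k}].$$
The row bounds in Lemma 9 give $\|G\|_2^2=d$ and $\|Y_k\|_2^2\le d$.

Expanding the products writes $G_\zeta$ as a sum over paths. A path contributes $2^{-M/2}(i\zeta)^j$ at the point $w\in V^n$ given by $w_c=v_{m\nu_c}$, where $\nu_c$ counts the active indices less than $c$. In particular, $w_1=v_0$ and $w_n=v_M$.

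Distinct paths give distinct points $w$. Otherwise two distinct words from one block would agree at a point of $V$, contradicting Lemma 7(i). Hence $j$ and $\omega$ are functions on the support of $G$. We have $G_\zeta=\zeta^jG$, and $|G|^2/d$ is the uniform distribution on paths.

Under this distribution $j$ is binomial with parameters $(M,1/2)$. Put $u=\omega-M/4$. By (1),
$$\|uG\|_2\le(\sqrt M/4+1/2)\sqrt d\le\sqrt{Md}.\tag{6}$$

Now enlarge the first index to $(l,w_1)$ and the last to $(w_n,l')$, where $0\le l,l'<N$. Define
$$g(l,w,l')=N^{-1}G(w),\qquad f_k(l,w,l')=N^{-1}z_k^{\,l'-l}\,\overline{Y_k(w)}.$$
Let $T$ be the triangular truncation
$$(Tg)(l,w,l')=\mathbf 1\big[\alpha(l,w_1)\le\beta(l'+M/4,w_n)\big]\,g(l,w,l').$$

**Proposition 10.** *With these definitions,*
$$\|g\|_\theta\le3^nd^{1/t},\tag{7}$$
$$N|1-z_k|\,|\langle Tg,f_k\rangle|\ge\tfrac12\,9^{-\nu}d\qquad(k\in\mathcal K).\tag{8}$$
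*Moreover, every tensor $h$ on the same index sets satisfies*
$$\|h\|_\theta\gtrsim d^{-1/t'}\Big(\sum_{k\in\mathcal K}k^{\delta t}|\langle h,f_k\rangle|^t\Big)^{1/t}.\tag{9}$$

*Proof.* The matrices $x_c(1)$ are unitary, so Lemmas 5 and 6 give (7).

Lemma 5 applied to $1-\theta$, together with (5), gives
$$\|\overline{Y_k}\|_{1-\theta}\le3^nd^{1/t'}A_k^{-\delta/2}\lesssim d^{1/t'}k^{-\delta}.$$
The vectors $N^{-1/2}(z_k^l)_{0\le l<N}$ are orthonormal. By Lemma 6,
$$\Big\|\sum_k a_kf_k\Big\|_{1-\theta}\lesssim d^{1/t'}\Big(\sum_k|a_k|^{t'}k^{-\delta t'}\Big)^{1/t'}$$
for all scalars $a_k$. Duality gives (9).

To prove (8), fix $k$ and write $z=z_k$ and $\zeta=\zeta_k$. We make three approximations.

*First, replace $T$ by a truncation in $\omega$.* Put $g_0=\mathbf 1[l'-l\ge u(w)]\,g$. By Lemma 7(ii), $\|Tg-g_0\|_2\le\sqrt{\varepsilon d}$. Since $\|f_k\|_2\le\sqrt d$,
$$N|1-z|\,|\langle Tg-g_0,f_k\rangle|\le2N\sqrt\varepsilon\,d=d/L.\tag{10}$$

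*Second, sum over $l$ and $l'$.* With $b(r)=(1-|r|/N)_+$,
$$N\langle g_0,f_k\rangle=\sum_wG(w)\overline{Y_k(w)}\sum_{r\ge u(w)}b(r)z^r.$$
Summation by parts gives
$$(1-z)\sum_{r\ge u}b(r)z^r=b(u)z^u+\sum_{r>u}(b(r)-b(r-1))z^r.$$
The last sum consists of at most two geometric sums, with coefficients $\pm1/N$. Its modulus is therefore at most $4/(N|1-z|)\le1/k$. Also $|b(u)-1|\le|u|/N$, and (1) gives
$$|z^{M/4+u}-\zeta^j|=|\zeta^{2\omega}-\zeta^j|\le\pi k/N.$$
By Cauchy–Schwarz and (6),
$$\Big|N(1-z)z^{M/4}\langle g_0,f_k\rangle-\sum_wG_\zeta(w)\overline{Y_k(w)}\Big|
\le d\Big(\frac{\sqrt M}N+\frac1k+\frac{\pi k}N\Big)\le\frac{(2+\pi)d}L.\tag{11}$$

*Third, evaluate the remaining sum.* It equals $\mathbf 1^{\mathsf T}Z_1\cdots Z_{n-1}\mathbf 1$, where
$$Z_c(v,v')=x_c(\zeta)(v,v')\,\overline{y_{c,k}(v,v')}.$$
For inactive $c$ this is the identity matrix. For active $c$, Lemma 9 and Cauchy–Schwarz show that its absolute row sums are at most one. Its row sums are the diagonal entries of $x_c(\zeta)y_{c,k}^*$, so they lie within $\eta$ of the number $\rho\in[1/9,1]$ from Lemma 8. Applying the matrices to $\mathbf 1$ one at a time gives
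$$\|Z_1\cdots Z_{n-1}\mathbf 1-\rho^\nu\mathbf 1\|_{\ell_\infty}\le\nu\eta=1/L.$$
Consequently,
$$\Big|\sum_wG_\zeta(w)\overline{Y_k(w)}-d\rho^\nu\Big|\le d/L.\tag{12}$$

The errors in (10)–(12) total less than $8d/L=\frac129^{-\nu}d$. Since $\rho^\nu\ge9^{-\nu}$, this proves (8). ∎

**Proof of necessity in Theorem 1.** If $|\theta_1-\theta_n|=1$, fix unit vectors in the middle factors. This embeds $S_1$ or $S_\infty$ into $X_\theta$, which is therefore not UMD.

Otherwise, use the identity
$$\operatorname{var}(\theta)=2\delta+\theta_1-\theta_n=2\delta+2/t-1.$$
If $\operatorname{var}(\theta)\ge1$, it gives $\delta\ge1-1/t>0$. So the construction applies, and $(\delta-1)t\ge-1$. By (5) and (8), $|\langle Tg,f_k\rangle|\gtrsim d/k$. Now (7) and (9) give
$$\frac{\|Tg\|_\theta}{\|g\|_\theta}\gtrsim\Big(\sum_{L\le k\le N/L}k^{(\delta-1)t}\Big)^{1/t}\ge\Big(\sum_{L\le k\le N/L}\frac1k\Big)^{1/t}.\tag{13}$$
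As $m\to\infty$, we have $N\to\infty$ while $L$ stays fixed. By Lemma 4, $X_\theta$ is not UMD. ∎

## 7. Proof of Theorem 2

We use two consequences of Pisier's Fubini and interpolation theorems [P2, Chapter 3].

First, if $E$ is $\mathrm{OUMD}_p$, then so is $S_p[E]$: tensor the filtration with a matrix algebra. Taking commutative filtrations shows that $S_p[E]$ is then UMD.

Second, if $E_i$ is $\mathrm{OUMD}_{p_i}$ for $i=0,1$, then $[E_0,E_1]_s$ is $\mathrm{OUMD}_p$ for $1/p=(1-s)/p_0+s/p_1$.

Recall also that $L_r(\mathcal M)$ is $\mathrm{OUMD}_r$ [PX], and that $OH=C_2$ is $\mathrm{OUMD}_r$ for all $1<r<\infty$ (Musat; see [Q, Appendix]). Finally, $L_2(\mathcal M)$ is an operator Hilbert space $OH(I)$ [P1].

**(a)** The stated condition is equivalent to
$$|1/p-1/q|+|1/q-1/2|<1/2.\tag{14}$$
Under (14), the point $(1/p,1/q)$ is a convex combination of points $(a,a)$ and $(b,1/2)$ with $0<a,b<1$. Interpolation proves sufficiency.

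Suppose (14) fails. The algebra $\mathcal M$ contains infinitely many orthogonal nonzero projections of finite trace. Hence $L_q(\mathcal M)$ contains $\ell_q$ completely isometrically, and it suffices to show that $S_p[\ell_q]$ is not UMD. Since $S_p[\ell_q]^*=S_{p'}[\ell_{q'}]$ and (14) is invariant under conjugating both exponents, we may assume $q\le2$.

By (F5), $S_p[S_q]=X_\theta$ for
$$\theta=(1/p,\ 1/q,\ 1-1/q,\ 1-1/p).$$
Here $\operatorname{var}(\theta)\ge1$ and $|\theta_1-\theta_4|<1$. The index $c=2$ is inactive, so the tensors $g$ of Section 6 are supported on $w_2=w_3$. As $\ell_q$ is the diagonal of $S_q$, they lie in the coordinate subspace $S_p[\ell_q]$. Apply (13) and Lemma 4.

**(b)** We have $S_p[C]=X_{(1/p,\,0,\,1-1/p)}$ and $S_p[R]=X_{(1/p,\,1,\,1-1/p)}$. Both parameter vectors have variation exactly one, so Theorem 1 applies.

**(c)** Let $E$ be the iterated space and $\sigma$ the sum in the statement. By (F5), $S_p[E]=X_\theta$ with $\operatorname{var}(\theta)=2\sigma$. This proves necessity.

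If $\sigma=0$, then $E=OH$. If $0<\sigma<1/2$, the vector $(1/q_0,\dots,1/q_k)$ is a convex combination, with weights $|1/q_i-1/q_{i+1}|/\sigma$, of the vectors
$$(\underbrace{1/r_i,\dots,1/r_i}_{i+1},1/2,\dots,1/2),\qquad 1/r_i=1/2+\sigma\operatorname{sgn}(1/q_i-1/q_{i+1}).$$
Each of these corresponds to the exponent $r_i$ and one of the spaces $OH$, $S_{r_i}[OH]$ or $S_{r_i}$. All three are $\mathrm{OUMD}_{r_i}$. Interpolation proves sufficiency.

**(d)** Write the interval as $\{p:|1/p-1/q|<h\}$ with $0<h\le\min(1/q,1/q')$. The function
$$r\mapsto|1/q-1/r|+|1/r-1/2|$$
is at most $1/2-h$ at $r=q$, and it tends to $1/q+1/2$ as $r\to\infty$. Choose $r$ at which it equals $1/2-h$, and apply (c) to $S_q[S_r]$. ∎

## 8. Proof of Theorem 3

Apply Section 6 with $n=2$ and $\theta=(1/q,1-1/q)$. Then $X_\theta=S_q$, $t=q$ and $\delta=1-2/q>0$.

Let $J$ be the matrix with rows indexed by $(l,w)$, columns indexed by $w'$, and entries $N^{-1/2}G(w,w')$. It is an isometry on $\ell_2(V)$, so $\|J\|_{S_q}=d^{1/q}$.

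Write $\beta_r(w')=\beta(r+M/4,w')$ for $0\le r<N$. Let $J_r$ be the truncation of $J$ to the entries with $\alpha(l,w)\le\beta_r(w')$. Put $\Delta_r=J_r-J_{r-1}$ for $1\le r<N$. As a block row,
$$Tg=N^{-1/2}(J_0,\dots,J_{N-1}).$$
Consider its cyclic difference
$$h=N^{-1/2}(J_0-J_{N-1},\ \Delta_1,\dots,\Delta_{N-1}).$$
Since $z_k^N=1$, we have $\langle h,f_k\rangle=(1-z_k)\langle Tg,f_k\rangle$. For large $N$, (8) and (9) give
$$\|h\|_{S_q}\gtrsim d^{1/q}N^{-1}\Big(\sum_{L\le k\le N/L}k^{q-2}\Big)^{1/q}\gtrsim d^{1/q}N^{-1/q}.$$
As $S_q$ is UMD, Lemma 4 gives $\|J_0-J_{N-1}\|_{S_q}\lesssim d^{1/q}$. Removing this block, we obtain for large $N$
$$\Big\|\Big(\sum_{r=1}^{N-1}\Delta_r\Delta_r^*\Big)^{1/2}\Big\|_{S_q}\gtrsim N^{1/2-1/q}\|J\|_{S_q}.\tag{15}$$

It remains to realize the columns of the $\Delta_r$ as Fourier projections of one function. Let $B$ exceed all values of $|\alpha|+1$ and $|\beta|+1$. Choose integers $n_{w'}$ such that the intervals $n_{w'}+[-B,B]$, $w'\in V$, are disjoint. Then the open intervals
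$$I_{w',r}=n_{w'}+\tfrac12+\big(\beta_{r-1}(w'),\,\beta_r(w')\big)\qquad(w'\in V,\ 1\le r<N)$$
are pairwise disjoint.

Take a nonzero Schwartz function $\chi$ with Fourier support in $(-1/2,1/2)$, using the characters $e^{2\pi is\xi}$. Put
$$F(s)=\chi(s)U_sJU_s',\qquad U_s=\operatorname{diag}(e^{2\pi is\alpha(l,w)}),\qquad U_s'=\operatorname{diag}(e^{2\pi isn_{w'}}).$$
Then $\|F(s)\|_{S_q}=|\chi(s)|\,\|J\|_{S_q}$, and
$$S_{I_{w',r}}F(s)=\chi(s)U_s\Delta_re_{w'w'}U_s'.$$

For any matrices $a_I$, convexity of the $S_{q/2}$-norm gives
$$\mathbb E\Big\|\sum\varepsilon_Ia_I\Big\|_{S_q}^2\ge\Big\|\sum a_Ia_I^*\Big\|_{S_{q/2}}.$$
Apply this to $a_I=S_IF(s)$, for which
$$\sum a_Ia_I^*=|\chi(s)|^2\,U_s\Big(\sum_r\Delta_r\Delta_r^*\Big)U_s^*.$$
Since $p\ge2$, (15) yields
$$\Big(\mathbb E\Big\|\sum_I\varepsilon_IS_IF\Big\|_{L_p(\mathbb R;S_q)}^p\Big)^{1/p}\gtrsim N^{1/2-1/q}\,\|F\|_{L_p(\mathbb R;S_q)}.$$
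Letting $N\to\infty$ shows that $S_q$ fails $\mathrm{LPR}_p$. The last assertion of the theorem follows because $S_q$ is UMD and has type 2. ∎
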